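\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,fullpage}
\usepackage[T1]{fontenc}
\def\RR{\mathbb R}\def\ZZ{\mathbb Z}\def\EE{\mathbb E}\def\PP{\mathbb P}
\def\ee{\mathcal E}\def\rec{\mathfrak r}\def\eps{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\begin{document}
\title{Multiple expansions and gaps of spectra in rational bases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11A63, Secondary: 11J87, 28A80, 60F99}
\keywords{Expansions in non-integer bases, multiple expansions, spectra,
Bernoulli convolutions, local limit theorem}

\begin{abstract}
Erd\H os, Jo\'o and Komornik asked in 1990 for which bases $q$ the gaps between
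the sums of distinct powers of $q$ tend to zero. Komornik conjectured that this
happens for all non-Pisot numbers below the Golden Ratio. We prove his conjecture
for every rational base.

We deduce it from a uniform local limit theorem. In particular, in every rational
base below the Golden Ratio the Bernoulli convolution has a continuous density,
which is positive in the interior of its support.

In the same bases we obtain, for every interior point $x$, an asymptotic formula
for the number of prefixes of the expansions of $x$.
\end{abstract}
\maketitle

\section{Introduction}\label{s1}

Let $q>1$. A sequence $(c_i)$ of zeros and ones is an \emph{expansion} of $x$ in
\emph{base} $q$ if
\[
(c_i)_q:=\sum_{i=1}^\infty\frac{c_i}{q^i}=x.
\]
For $q\le2$ each $x\in[0,\frac1{q-1}]$ has at least one expansion \cite{R}.

The Golden Ratio $\varphi\approx1.61803$ divides the theory into two parts. Above
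it some interior points have only finitely many expansions. Zou, Lu and Komornik
\cite{ZLK} described the graphs generating the unique expansions, and determined in
many bases the dimension of the set of numbers with exactly $j$ expansions. Below
$\varphi$ every interior point has a continuum of expansions \cite{EJK90}. The
counting problem then concerns the finite prefixes of the expansions of $x$: how many
are there, and how are their remainders distributed?

The second question leads to one of the oldest problems of the subject. Arrange the
\emph{spectrum} of $q$, i.e., the set of finite sums $c_0+c_1q+\dots+c_nq^n$ with
digits $0$ and $1$, into a sequence $0=y_0<y_1<\cdots$, and put
\[
L(q):=\limsup_{n\to\infty}(y_{n+1}-y_n).
\]
Erd\H os, Jo\'o and Komornik \cite{EJK90} asked when $L(q)=0$. We have $L(q)>0$ if
$q\ge\varphi$ or if $q$ is a Pisot number \cite{EJK90,EK}. Komornik conjectured that
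$L(q)=0$ in all other cases; see \cite[Section 1]{F}. The equality $L(q)=0$ was
proved for $q\le\sqrt[3]2$ in \cite{EK,AK}, and by Feng \cite{F} for all $q<\sqrt2$
whose square is not a Pisot number. Feng's proof treats the even and the odd powers
separately, and this stops working at $\sqrt2$.

Our first theorem solves the problem for all rational bases.

\begin{theorem}\label{t11}
Let $q>1$ be rational. Then $L(q)=0$ if and only if $q<\varphi$.
\end{theorem}

We prove it by counting the representations. Let the digits be independent and
uniformly distributed. We denote by $\nu$ the law of $(c_i)_q$, the \emph{Bernoulli
convolution}, and by $\nu_N$ the law of $c_0+c_1q+\dots+c_{N-1}q^{N-1}$.

\begin{theorem}\label{t12}
Let $q$ be rational and $1<q<2^{89/128}\approx1.6192$. Then $\nu$ has a continuous
density $f$, and for every $h>0$
\[
\lim_{N\to\infty}\ \sup_{x\in\RR}\ \bigl|q^N\nu_N([x,x+h])-hf(q^{-N}x)\bigr|=0.
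\]
\end{theorem}

\begin{theorem}\label{t13}
If $q\in(1,\varphi)$ is rational, then $f>0$ on $(0,\frac1{q-1})$.
\end{theorem}

These theorems answer both questions on multiple expansions, at every point.

\begin{corollary}\label{c14}
Let $q\in(1,\varphi)$ be rational and $0<x<\frac1{q-1}$.
\begin{enumerate}[\upshape(i)]
\item The number of words $c_1\cdots c_N$ that begin some expansion of $x$ is
asymptotic to
\[
\frac{f(x)}{q-1}\Bigl(\frac2q\Bigr)^N.
\]
\item Their remainders $q^N\bigl(x-\sum_{i\le N}c_iq^{-i}\bigr)$ become
equidistributed in $[0,\frac1{q-1}]$.
\item For every word $w$ and all sufficiently large $N$, some expansion of $x$ has
the form $c_1\cdots c_Nw\cdots$.
\end{enumerate}
\end{corollary}

\begin{remark}\mbox{}
\begin{enumerate}[\upshape(i)]
\item The closest earlier result on $\nu$ is in the recent preprint \cite{P1}: for
every rational $q\in(1,2)$ there is a density belonging to $L^p$ for all $p<\infty$.
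By separating the even and odd powers, this gives a continuous density for rational
$q<\sqrt2$. Algebraic bases are treated in \cite{P2}, and explicit continuous
examples near $1$ were found by Kittle and Kogler \cite{KK}. We do not use these
results. Bounds in $L^p$ leave room for a thin exceptional set of points $x$, whereas
Theorem \ref{t11} allows none.
\item We do not settle Komornik's conjecture for irrational bases.
\end{enumerate}
\end{remark}

The proof has to overcome two difficulties. First, for $q>\sqrt2$ there are too few
digits to write $\nu$ as a convolution of two measures of dimension one by splitting
the digits. We use instead two \emph{correlated} random words. Their difference is
well distributed, while the positions where they agree are still numerous enough to
randomize their location.

Second, the Fourier transform of $\nu$ is not known to have power decay, because the
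numbers $\xi q^k$ might be close to integers for most $k$. We prove a structure
theorem for such $\xi$. They fall into few classes, and within a class all the freedom
is confined to long intervals of indices.

Several ingredients are borrowed. The rounding of $\xi q^k$ goes back to Pisot and to
Erd\H os \cite{E}. The Subspace Theorem was applied to such questions by Corvaja and
Zannier \cite{CZ}, and an estimate like Lemma \ref{l31} is \cite[Theorem 6.5]{P2}.
Lemma \ref{l42} is a $b$-adic form of Hochman's entropy argument \cite{H}. Reserving a
sparse set of digits for Fourier decay is an idea of Shmerkin \cite{S14}. The random
centres in Section \ref{s5} are familiar from the Elias bound in coding theory, and
the positivity argument there is of Griffiths--Ginibre type \cite{G}.

The paper is organized as follows. Section \ref{s2} contains the results that we
quote, and our notation. The structure theorem (Corollary \ref{c45}) is proved in
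Sections \ref{s3} and \ref{s4}, and the correlated words appear in Section \ref{s5}.
The main theorems are proved in Sections \ref{s6} and \ref{s7}. We end with an example
and some comments.

\section{A review of some earlier results, and a list of notations}\label{s2}

From now on $q=a/b\in(1,2)$, where $a$ and $b$ are coprime. We set $\rho:=1/q$ and
$B:=a+b$. Since $q$ is not an algebraic integer, the $2^n$ sums $\sum_{k<n}c_kq^k$ are
distinct, and they are $b^{-n}$-separated. Intervals of indices consist of integers.
The letters $C,c$ denote positive constants that may change from line to line.

\subsection{Earlier results}

We need the following consequence of the Subspace Theorem
\cite[Theorem 2]{Ev}.

\begin{proposition}[Evertse]\label{p21}
Let $S$ be a finite set of places of $\mathbb Q$ containing $\infty$, and let $p\in S$,
$n\ge0$, $\eps>0$. There is $c>0$ such that all integers $x_0,\dots,x_n$ with no
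vanishing non-empty subsum satisfy
\[
|x_0+\dots+x_n|_p\prod_i\prod_{v\in S}|x_i|_v\ge
c\,\max_i|x_i|_p\,\bigl(\max_i|x_i|\bigr)^{-\eps}.
\]
\end{proposition}

The next statement is a special case of \cite[Theorem 1.11]{S19}, obtained by letting
the exponent of the norms there tend to infinity.

\begin{proposition}[Shmerkin]\label{p22}
Let $\sigma$ be a uniquely ergodic homeomorphism of a compact metric space, let
$0<\lambda<1$, and let $y\mapsto D(y)$ be a locally constant family of finite subsets
of $\RR$ with $|D(y)|\ge1/\lambda$. Assume that for all $y$ and $n$ the sums
$\sum_{i<n}d_i\lambda^i$, $d_i\in D(\sigma^iy)$, are distinct and $c^n$-separated. Then
the uniform measure on these sums gives mass at most $\lambda^ne^{o(n)}$ to each
interval of length $\lambda^n$, uniformly in $y$.
\end{proposition}

A set is \emph{$\kappa$-porous} if every interval $E$ has a subinterval of length
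$\kappa|E|$ disjoint from it. Let $\mathcal N(A,\eps)$ be the least number of intervals
of length $\eps$ covering $A$. A measure on a porous set has no almost uniform
components, so the inverse theorem \cite[Theorem 2.7]{H} gives the following.

\begin{proposition}[Hochman]\label{p23}
Given $\kappa,\sigma>0$, there is $\delta>0$ with the following property. If $A,A'$ are
non-empty subsets of a fixed bounded interval, $A$ is $\kappa$-porous and
$\mathcal N(A',\eps)\ge\eps^{-\sigma}$, then
$\mathcal N(A+A',\eps)\ge\eps^{-\delta}\mathcal N(A,\eps)$, provided that $\eps$ is
smaller than a bound independent of $A$ and $A'$.
\end{proposition}

We write $H$ for entropy and $\mathrm I$ for mutual information, with natural
logarithms. If $U^{(r)}$ is a sum of $r$ independent copies of $U$, and $W$ is
independent of them, then the Kaimanovich--Vershik inequality \cite{KV} states that
\begin{equation}\label{21}
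H(W+U^{(r)})-H(W)\le r\bigl(H(W+U)-H(W)\bigr)
\end{equation}
in any abelian group.

\subsection{Flat measures}

We call $D\subset\{0,1\}^T$ \emph{rich} if $|D|\ge q^T$.

\begin{lemma}\label{l24}
Fix $T$. Let $c_0\cdots c_{nT-1}$ be a concatenation of $n$ independent words, each
uniformly distributed on some rich set. Then $\sum c_kq^k$ lies in any given unit
interval with probability at most $q^{-nT}e^{o(n)}$, uniformly in the rich sets.
\end{lemma}

\begin{proof}
List the rich sets starting from the highest powers, and let $u_n$ be the logarithm of
$Cq^{nT}$ times the largest such probability. For a suitable $C$, $(u_n)$ is a
subadditive sequence of continuous functions on the full shift whose symbols are the
rich sets. By \cite[Theorem 1]{Sc}, $\lim\frac1n\max u_n$ is the supremum of
$\lim\frac1n\int u_n$ over the ergodic measures.

By the Jewett--Krieger theorem \cite{K}, each ergodic measure has a uniquely ergodic
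model on a Cantor set or a finite set. On this model the first symbol agrees with a
locally constant function outside a set of measure at most $\eps$. Changing one symbol
changes $u_n$ by at most $T\log2$. Hence Proposition \ref{p22} gives
$\lim\frac1n\int u_n\le\eps T\log2$ for every $\eps>0$.
\end{proof}

Let $I=[u,v)$. A probability measure is \emph{$K$-flat on $I$} if it is carried by
$[0,\frac{q^v}{q-1}]$ and gives mass at most $Kq^{u-v}$ to each interval of length
$q^u$. The intervals $[jq^{-k},(j+1)q^{-k})$, $j\in\ZZ$, are the \emph{cells of level
$k$}. A function $g\ge0$ is \emph{$K$-thin on $I$} if for each cell $E$ of level $u$ we
have $\sum_{E'}\sup_{E'}g\le K$, where $E'$ runs over the cells of level $v$ meeting
$E$.

\begin{lemma}\label{l25}
Let $[u,v)$ be partitioned into intervals $I_j$.
\begin{enumerate}[\upshape(i)]
\item If $\pi_j$ is $K_j$-flat on $I_j$, then the convolution of the $\pi_j$ gives mass
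at most $q^{u-v}\prod(CK_j)$ to each interval of length $q^u$.
\item If $g_j$ is $K_j$-thin on $I_j$, then $\int_E\prod g_j\le q^{-v}\prod K_j$ for
each cell $E$ of level $u$.
\item If $\pi$ is $K$-flat on $[u,v)$, then $|\hat\pi|^2$ is $CK$-thin there.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), choose the summands in decreasing order of size. The one belonging to
$I_j=[u_j,v_j)$ must then lie in a known interval of length $Cq^{u_j}$. Part (ii)
follows by induction.

For (iii), convolve a modulation of $\pi$ with the uniform density on $[0,q^u/10]$.
Plancherel's theorem gives $\int|\hat\pi|^2\le CKq^{-v}$ over each interval of length
$3q^{-u}$, and the same bound for $q^{-v}\hat\pi'$. It remains to add up the
inequalities
$\sup_{E'}|\hat\pi|^2\le\int_{E'}\bigl(q^v|\hat\pi|^2+2|\hat\pi\hat\pi'|\bigr)$.
\end{proof}

\subsection{List of the principal notations}

\begin{itemize}
\item $\nu_I$ is the law of $\sum_{k\in I}c_kq^k$, so that
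$|\hat\nu_I(\xi)|^2=\prod_{k\in I}\cos^2(\pi\xi q^k)$.
\item For $I=[u,v)$, $\lambda_I$ is the uniform measure on
$\{q^vl/a^{|I|}:0\le l<a^{|I|}\}$. It is $2$-flat on $I$.
\item $\|x\|$ is the distance from $x$ to $\ZZ$.
\item $\ee(\xi,I):=\sum_{k\in I}\|\xi q^k\|$ and $\ee_N(\xi):=\ee(\xi,[0,N])$. Both are
subadditive in $\xi$.
\item $F(N,t):=\{\xi:|\xi|\le R,\ \ee_N(\xi)\le t\}$. Here $N\ge2$, and $R\ge1$ is an
arbitrary fixed number on which the constants may depend.
\item $V_I(s):=\sum_{k\in I}s_k\rho^k$ for a sequence of integers $s=(s_k)$.
\end{itemize}

\section{Geometric progressions close to the integers}\label{s3}

A \emph{rounding} of $\xi$ is a sequence of integers $m_0,\dots,m_N$ whose errors
$e_k:=\xi q^k-m_k$ satisfy $|e_k|<3/4$. Its \emph{carries} are the integers
\[
s_k:=bm_{k+1}-am_k=ae_k-be_{k+1},\qquad0\le k<N;
\]
we put $s_k:=0$ for all other $k$. We have $|s_k|<B$, and
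\begin{equation}\label{31}
V_{[u,v)}(s)=a(m_v\rho^v-m_u\rho^u)=a(e_u\rho^u-e_v\rho^v),\qquad0\le u\le v\le N.
\end{equation}
Equivalently,
\begin{equation}\label{32}
b^{v-u}m_v=a^{v-u}m_u+\sum_{u\le k<v}s_kb^{k-u}a^{v-1-k}.
\end{equation}

\begin{lemma}\label{l31}
For each $A\ge1$ there is an integer $L_A$ such that $\ee(\zeta,[2L,16L))>A$ whenever
$L\ge L_A$ and $q^{-L}\le|\zeta|\le1$.
\end{lemma}

\begin{proof}
Assume that $\ee(\zeta,[2L,16L))\le A$. Round $\zeta q^k$ to the nearest integers, and
use \eqref{32} with $u=2L$, $v=15L$. We have $\sum_{u\le k<v}|s_k|\le AB$, and
$AB<|m_u|\le4^L$ for large $L$. Hence no vanishing subsum of the right side contains
$x_0:=a^{13L}m_u$. We delete vanishing subsums as long as there are any.

Apply Proposition \ref{p21} to the remaining terms, whose number is bounded. Let $S$
consist of $\infty$ and the prime factors of $ab$, let $p\mid b$ and $a^\eps=\sqrt2$.
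Since $|x_0|_p\ge1/|m_u|$, we obtain
\[
2^{-13L}|m_u|\ge c_A|m_u|^{-1}\bigl(a^{13L}|m_u|\bigr)^{-\eps}.
\]
Thus $c_A2^{13L/2}\le|m_u|^3\le2^{6L}$, so that $L$ is bounded.
\end{proof}

We may assume that $q^{-L_A}\le1/4$. Applying the lemma to $\zeta=q^{-j}\xi$, with a
fixed $j$ and $L=8^i$, we see that
\begin{equation}\label{33}
\ee_N(\xi)/\log N\to\infty\quad\text{uniformly on compact subsets of }\RR\setminus\{0\}.
\end{equation}

\begin{lemma}\label{l32}
For each integer $Q\ge1$ there are $C,c>0$ such that, for every residue class $P$
modulo $Q$, every interval $I$ and every $\xi$,
\[
|\hat\nu_{I\cap P}(\xi)|^2\le Ce^{-c\,\ee(\xi,I)}.
\]
\end{lemma}

\begin{proof}
Round to the nearest integers, and call $k\in I\cap P$ small if $|e_k|<a^{-Q}/2$. If $k$
and $k+Q$ are small, then $b^Qm_{k+Q}=a^Qm_k$. Hence $q^im_k\in\ZZ$ and
$\|\xi q^{k+i}\|\le\rho^{Q-i}|e_{k+Q}|$ for $0\le i\le Q$. Each run of small indices
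therefore spans an interval contributing $O(1)$ to $\ee(\xi,I)$. So
$\ee(\xi,I)\le C(1+n)$, where $n$ is the number of the other indices in $I\cap P$. At
each of those, $\cos^2(\pi\xi q^k)\le1-c$.
\end{proof}

Next we show that two numbers with small $\ee_N$ can separate only at predictable
scales.

\begin{lemma}\label{l33}
Let $A\ge1$ and $t\ge A\log N$. The set $\{\xi\in\RR:\ee_N(\xi)\le t\}$ can be divided
into at most $e^{C_0t/A}$ classes, where $C_0$ is an absolute constant, with the
following property. To each class there belongs a set $G\subset[0,N)$ with
$|G|\le C_At$ such that, if $\xi,\xi'$ lie in the class, $0\le k<N$ and
\begin{equation}\label{34}
\tfrac14<q^k|\xi-\xi'|\le\tfrac12,
\end{equation}
then $k\in G$.
\end{lemma}

\begin{proof}
Fix a power of two $L'\ge16L_{2A}$. Given $\xi$, a dyadic interval $[u,u+L)$ with
$L\ge L'$ and $0\le u<N$ has type 1 if $\ee(\xi,[u,u+2L))\le A$. Otherwise it has type
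2 if $\ee(\xi,[u+4L,u+32L))\le A$, and type 3 if not.

Start with the shortest such interval containing $[0,N)$. Halve repeatedly each
interval of type 3 that is longer than $L'$, and discard the halves lying beyond
$[0,N)$. The class of $\xi$ is the resulting tree, labeled with the types. Let $G$ be
the part of $[0,N)$ covered by the leaves of type 3.

Assume \eqref{34}. If $k$ lies in a leaf of type 1, then Lemma \ref{l31} is
contradicted by $q^k(\xi-\xi')$, with $2A$ and $L_{2A}$ in place of $A$ and $L$. If $k$
lies in a leaf $[u,u+L)$ of type 2, then it is contradicted by $q^u(\xi-\xi')$, with
$2A$ and $2L$. Hence $k\in G$.

It remains to show that there are $O(t/A)$ intervals of type 3, because this bounds both
$|G|$ and the number of trees. Only $O(\log N)$ of them satisfy $u+32L>N$. Let $z(L)$
be the number of the others of length $L$. Let $P$ be the set of $k\in[0,N]$ at which
$\lfloor\ee_k(\xi)/A\rfloor$ increases; then $|P|\le t/A$. For each interval counted by
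$z(L)$, the set $P$ meets both $[u,u+2L)$ and $[u+4L,u+32L)$.

Keep at least $z(L)/64$ of these intervals, with $u/L$ in one class modulo $64$. In an
optimal cover of $P$ by intervals of length $L$, at least two intervals meet each
$[u,u+32L)$, and they can all be replaced by one interval of length $64L$. Therefore
\[
z(L)\le64\bigl(\mathcal N(P,L)-\mathcal N(P,64L)\bigr).
\]
Summing over the powers of two we get $\sum z(L)\le384|P|$.
\end{proof}

Put $\kappa:=1/(4B)$ and $S(\xi):=\{k\in[0,N]:\|\xi q^k\|\ge\kappa\}$. If
$k,k+1\notin S(\xi)$, then $|e_k|,|e_{k+1}|<\kappa$ for every rounding, and hence
$s_k=0$. In particular,
\begin{equation}\label{35}
\text{a rounding of $\xi\in F(N,t)$ has at most $8Bt$ non-zero carries.}
\end{equation}

\begin{proposition}\label{p34}
For each $\delta>0$ there is $K$ with the following property. If $t\ge K\log N$, then
there is a family of at most $e^{\delta t}$ sets $J\subset[0,N)$ with $|J|\le Kt$ such
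that the carries of every rounding of every $\xi\in F(N,t)$ vanish outside one of them.
\end{proposition}

\begin{proof}
It suffices to cover the sets $S(\xi)$. Let $X$ be any random variable with finitely
many values in $F(N,t)$. We construct a random set $J\supset S(X)$ such that
\begin{equation}\label{36}
\EE|J|\le K't\quad\text{and}\quad\mathrm I(X;J)\le6\delta t,
\end{equation}
where $K'$ does not depend on $X$, $N$ and $t$.

Choose $A_1\ge1$ with $C_0/A_1\le\delta$. By the concavity of entropy we may then fix
$\eta\in(0,1)$ such that the following holds for all $x>0$. If a random word over
$\ZZ/10\ZZ$ has length at most $C_{A_1}x$, and on average at most $21\eta x$ non-zero
letters, then its entropy, given its length, is at most $\delta x$.

\emph{Step 1.} We define random sets $\varnothing=J_0\subset J_1\subset\cdots$ with
$\EE|J_i|\le K_it$ and $\mathrm I(X;J_i)\le i\eta\delta t$. Given $J_i$, fix an integer
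$r>K_i/\eta$ and $A_2\ge1$ with $C_0r/A_2\le\eta\delta$. Let $X_1=X,X_2,\dots,X_r$ be
conditionally independent and identically distributed given $J_i$, and put
$Y:=X_1+\dots+X_r$. Then $\ee_N(Y)\le rt$. Apply Lemma \ref{l33} with $rt$ in place of
$t$, for $A=A_1$ and $A=A_2$. Let $G_1$ and $G_2$ be the sets belonging to the two
classes of $Y$, and set $J_{i+1}:=J_i\cup G_2$. Since $H(G_2)\le\eta\delta t$, this set
has the required properties.

As $\ee_N(X)\le t$, for some $i\le1/\eta$ we have
\[
\EE\,\ee(X,G_2\setminus J_i)\le\eta t.
\]
We fix this $i$ and the corresponding $r,X_j,Y,G_1,G_2$. By symmetry the last inequality
holds for each $X_j$.

\emph{Step 2.} Let $Y'$ be the multiple of $\kappa q^{-N}/8$ nearest to $Y$. Consider
the following data: $\lfloor2Y\rfloor$, the two classes of $Y$, and the residues modulo
$10$ of the integers nearest to $10Yq^k$ for $k\in G_1\cap G_2$. Two values of $Y$ with
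the same data differ by less than $q^{-N}$. Indeed, otherwise they would satisfy
\eqref{34} for some $0\le k<N$, this $k$ would lie in $G_1\cap G_2$, and the residues
at $k$ would differ.

A non-zero residue requires $\|Yq^k\|\ge1/20$, so the mean number of non-zero residues
is at most $K_it+20r\eta t\le21\eta rt$. Hence
$H(Y')\le3\delta rt+\log(Cr)\le4\delta rt$ if $K$ is large. By conditional independence
and symmetry,
\[
\mathrm I(X;Y'\mid J_i)\le H(Y')/r\le4\delta t.
\]

\emph{Step 3.} Let $p_k:=\EE(\|Xq^k\|\mid J_i)$, so that $\sum_{k=0}^Np_k\le t$. For a
small $\eps>0$ set
\[
J':=\{k\in[0,N]:p_k\ge\eps\ \text{ or }\ \|Y'q^k\|\ge\kappa/4\},\qquad J:=J'\cup S(X).
\]
Then $|J|\le t/\eps+9rt/\kappa$. If $k\in S(X)\setminus J'$, then $p_k<\eps$,
$\|X_1q^k\|\ge\kappa$ and $\sum_{j\ge2}\|X_jq^k\|\ge\kappa/2$. Given $J_i$, this event
has probability at most $2rp_k^2/\kappa^2$. For small $\eps$ its entropy is therefore at
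most $\delta p_k$, and so $H(S(X)\setminus J'\mid J_i)\le\delta t$. Since $J$ is a
function of $J_i$, $Y'$ and $S(X)\setminus J'$, we obtain \eqref{36}.

\emph{Step 4.} For a fixed set $E$ put $P(E):=\PP(S(X)\subset E)$. As $S(X)\subset J$,
we have $\mathrm I(X;J)\ge-\EE\log P(J)$. By \eqref{36} and Markov's inequality, some
$E$ satisfies $|E|\le3K't$ and $P(E)\ge e^{-18\delta t}$. We apply this repeatedly,
taking $S(X)$ uniformly distributed on the sets $S(\xi)$ that are not yet covered. There
are at most $2^{N+1}$ such sets, so at most $(N+2)e^{18\delta t}\le e^{19\delta t}$
steps are needed. Since $\delta$ is arbitrary, the proof is complete.
\end{proof}

\begin{corollary}\label{c35}
For each $c>0$ there are an integer $\Lambda\ge2$ and $K$ such that, for all large $n$
and $N=\Lambda n$,
\[
\sum_E\ \sup_{\xi\in E\cap[-1,1]}e^{-c\,\ee_N(\xi)}\le N^K,
\]
where $E$ runs over the cells of level $n$ meeting $[-1,1]$.
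\end{corollary}

\begin{proof}
Apply Proposition \ref{p34} with $R=1$ and $\delta=c/4$, and call its constant $K_1$.
Choose $p$ with $(2B)^{K_1/p}\le e^\delta$, and let $\Lambda:=2\cdot8^p$. For each of the
sets $J$, one of the disjoint intervals $[2L,16L)$, where $L=8^in$ and $0\le i<p$,
contains at most $K_1t/p$ points of $J$. There are at most $e^{\delta t}$ possibilities
for the carries on this interval.

If roundings of $\xi$ and $\xi'$ have the same carries there, then
$\ee(\xi-\xi',[2L,16L))\le C$ by \eqref{31}. Hence $|\xi-\xi'|\notin[q^{-n},1]$ by Lemma
\ref{l31}. Consequently $F(N,t)$ meets at most $Ce^{ct/2}$ cells of level $n$ for all
$t\ge K_1\log N$. We conclude by summing over $t$.
\end{proof}

\section{The structure of the carries}\label{s4}

In this section congruence modulo $b^v$ means congruence modulo $b^v\ZZ[1/a]$. For a
random variable $U$ with finitely many values in $\ZZ[1/a]$, and for $I=[u,v)$, let
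\[
h_I(U):=H(U\bmod b^v\mid U\bmod b^u).
\]
This quantity is additive over adjacent intervals, and it is at most $|I|\log b$. It
does not decrease when an independent variable is added to $U$.

\begin{lemma}\label{l41}
Given $\ell\ge1$ and $\sigma>0$, for all sufficiently large $r$ the following holds. If
$|I|=\ell$ and $h_I(U)\ge\sigma$, then $h_{I+\ell}(U^{(r)})\ge\ell/2$.
\end{lemma}

\begin{proof}
Conditioning can only decrease $h_{I+\ell}$ on average. Write $I=[u,u+\ell)$, and
condition on the residues modulo $b^u$ of the summands. After translating them and
dividing by $b^u$, we regard them as elements of $\ZZ/b^{2\ell}\ZZ$. Independently, and
with probability at least $c=c(\ell,\sigma)>0$, each conditional law has two atoms of
mass at least $c$ that are incongruent modulo $b^\ell$. Such a law is a mixture in which
the uniform measure on these two atoms has weight at least $2c$. We condition also on
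the components chosen.

Now let $r\to\infty$. With probability tending to one, the number of summands that are
uniform on a translate of the same set $\{0,z\}$, with $b^\ell\nmid z$, tends to
infinity. Their sum is then almost uniform on a coset of the group generated by $z$.

Some prime $p\mid b$ divides $z$ to a lower power than it divides $b^\ell$. The group
therefore contains the $p$-primary part of $b^\ell\ZZ/b^{2\ell}\ZZ$, which has at least
$2^\ell$ elements. Thus $h_{I+\ell}(U^{(r)})\ge\ell\log2-o(1)$, uniformly in $U$.
\end{proof}

Given a finite set $J$ of non-negative integers, a number $B'$ and $I=[u,v)$, consider
the values $V_I(s)$ of the integer sequences vanishing outside $J$ and satisfying
$|s_k|\le B'$. We denote by $\Pi_I$ the largest number of distinct such values in one
class modulo $b^v$.

\begin{lemma}\label{l42}
Given $B',\eta>0$, there is $\gamma(B',\eta)>0$ such that for each $L$ there is $L^*$
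with the following property. If every interval of length $L$ contains at most
$\gamma(B',\eta)L$ points of $J$, then $\ZZ$ has a partition into intervals $I$ of a
common length $m\in[L,L^*]$ such that
\[
\sum_I\log\Pi_I\le\eta|J|.
\]
\end{lemma}

\begin{proof}
Let $Y_k$, $k\in J$, be independent and uniform on the integers of $[-M,M]$, where $M$
is large, and let $Y_k=0$ for $k\notin J$. For $I=[u,v)$ put
\[
\alpha(I):=H(V_I(Y)),\qquad\beta(I):=H(V_I(Y)\bmod b^v).
\]
Let $s$ be a random sequence of the above kind, independent of $Y$, such that $V_I(s)$
is uniform on $\Pi_I$ congruent values. Then $H(V_I(Y+s))\ge\beta(I)+\log\Pi_I$. On the
other hand $Y+s=Y'+(2M+1)z$, where $Y'$ has the law of $Y$, $z_k\in\{0,\pm1\}$ and
$\PP(z_k\ne0)\le B'/M$. Hence for large $M$
\begin{equation}\label{41}
\log\Pi_I\le\alpha(I)-\beta(I)+\tfrac\eta2|J\cap I|.
\end{equation}

Set $\gamma(B',\eta):=1/(4\log(2M+1))$ and $\sigma:=\eta/8$. Define
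\[
\bar\beta(m):=\frac1{m|J|}\sum_{u\in\ZZ}\beta([u,u+m)),
\]
and $\bar\alpha(m)$ likewise. Since $\beta$ is superadditive over adjacent intervals,
$\bar\beta(m)\le\bar\beta(m')\le\log(2M+1)$ whenever $m\mid m'$. By \eqref{41}, and by
averaging over the $m$ possible partitions, it suffices to find $m\in[L,L^*]$ with
$\bar\alpha(m)-\bar\beta(m)\le4\sigma$.

Let $L\mid\ell\mid m$, and let $r=r(\ell,\sigma)$ be given by Lemma \ref{l41}. Let
$I=[u,v)$ have length $m$, and cut $I^+:=[v,v+2m)$ into consecutive intervals $I_j$ of
length $\ell$. A difference of two values of $V_I(Y)$ has the form $\rho^ua^{1-m}z$ with
an integer $|z|\le2Mma^m$. As $a<b^2$, for $m$ large in terms of $\ell$ and $M$ distinct
values are incongruent modulo $b^{v+2m-\ell}$.

Let $U$ have the conditional law of $V_I(Y)$ given its residue modulo $b^v$, and let
$\EE$ denote the average over this residue. Then $\EE h_{I^+}(U)=\alpha(I)-\beta(I)$,
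and $h_{I_j}(U)=0$ for the last $j$. With $W:=V_{I^+}(Y)$ put
\[
\Gamma_j:=h_{I_j}(W+U^{(r)})-\beta(I_j)\ge0.
\]
Since $U$ and $W$ are constant modulo $b^v$, \eqref{21} gives
\[
\EE\sum_j\Gamma_j\le r\bigl(\beta(I\cup I^+)-\beta(I)-\beta(I^+)\bigr)
+\beta(I^+)-\sum_j\beta(I_j).
\]

If $I_j\cap J=\varnothing$, then $h_{I_j}(U)\le\Gamma_j$. If $h_{I_j}(U)\ge\sigma$, then
$\Gamma_{j+1}\ge\ell/4$ by Lemma \ref{l41}, because $\beta(I_{j+1})\le\ell/4$; hence
$h_{I_j}(U)\le4\Gamma_{j+1}\log b$. In the remaining case
$h_{I_j}(U)\le\sigma|J\cap I_j|$. Summing over $j$ and over the translates of $I$, we
obtain
\[
\bar\alpha(m)-\bar\beta(m)\le Cr\bigl(\bar\beta(6m)-\bar\beta(m)\bigr)
+C\bigl(\bar\beta(6m)-\bar\beta(\ell)\bigr)+2\sigma.
\]

Start with $\ell=L$. As $\bar\beta$ is bounded, the first term is at most $\sigma$ for
some sufficiently large $m=6^i\ell$ in a range independent of $J$. If the second term
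then exceeds $\sigma$, we start again with $\ell:=6m$. Each restart increases
$\bar\beta(\ell)$ by at least $\sigma/C$, so there are boundedly many restarts.
\end{proof}

Put $\theta:=1/\sqrt3$. For $0<\eps<1/20$, a rounding is \emph{$\eps$-admissible} if all
its errors lie in $[\theta-1-\eps,\theta+\eps]$. The irrationality of $\theta$ makes
these roundings almost unambiguous.

\begin{lemma}\label{l43}
For each $\delta>0$ there are $\eps$ and $C$ with the following property. Let
$I\subset[0,N)$ be an interval, and let an $\eps$-admissible rounding have carries $s$,
of which $n$ are non-zero on $I$. Then the carries $s'$ of the $\eps$-admissible
roundings (of all numbers) with $V_I(s')=V_I(s)$ have at most $Ce^{\delta n}$ different
restrictions to $I$.
\end{lemma}

\begin{proof}
Write $I=[u,v)$. For $u\le k\le v$ the number
\[
z_k:=a^{-1}q^kV_{[k,v)}(s-s')=-a^{-1}q^kV_{[u,k)}(s-s')
\]
belongs to $\ZZ[1/a]\cap\ZZ[1/b]=\ZZ$. These integers determine $s'$ on $I$, because
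$s_k-s'_k=az_k-bz_{k+1}$. By \eqref{31} we have $z_k=e_k-e'_k-\rho^{v-k}(e_v-e'_v)$, so
that $|z_k|\le2$. Call $k$ critical if $2\rho^{v-k}\le\eps$ and
$\|e_k-\theta\|\le2\eps$. Apart from boundedly many indices near $v$, we can have
$z_k\ne0$ only at critical indices. It thus suffices to show that at most $n/A$ indices
are critical, where $A\ge2/\delta$ is fixed.

The numbers $a^{-1}\sum_{i\ge0}d_i\rho^i$, with integers $|d_i|\le B$ of which at most
$A$ are non-zero, form a compact set of rationals. Its distance from $\theta+\ZZ$
exceeds $2\rho^\ell$ for some $\ell$. Take $2\eps\le\rho^\ell$. If $k$ is critical, then
$[k,k+\ell)\subset I$, and by \eqref{31} this interval contains more than $A$ non-zero
carries.

Finally, $a^ie_k-b^ie_{k+i}$ is an integer, whereas $(a^i-b^i)\theta$ is not. For small
$\eps$ two critical indices therefore cannot differ by any $i$ with $0<i<\ell$.
\end{proof}

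We now define a rule for inspecting the carries. Fix powers of two $T_1<T_2<\cdots$ and
positive integers $d_j$ with $d_j/T_j\to0$. Given $0\le n<N$, go through
$k=n,\dots,N-1$ in this order. We \emph{skip} $k$ if, for some $j$, we have already read
$d_j$ non-zero carries in the dyadic interval of length $T_j$ containing $k$. Otherwise
we \emph{read} $s_k$. The \emph{record} of the rounding consists of the indices read and
their carries.

A rounding has a given record if and only if it has the recorded carries at the recorded
indices. Each time a quota $d_j$ is reached, the rest of a dyadic interval is skipped.
These final segments, intersected with $[n,N)$, are nested or disjoint; we call the
maximal ones the \emph{skipped intervals}. The maximal intervals of indices read are the
\emph{read intervals}.

\begin{proposition}\label{p44}
For each $\delta>0$ there is $\eps>0$ such that for every rule there is $C$ with the
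following property. For all $n,N$ and $J\subset[0,N)$, the $\eps$-admissible roundings
of numbers $|\xi|\le R$ whose carries vanish outside $J$ have at most $Ce^{\delta|J|}$
records.
\end{proposition}

\begin{proof}
Take $\eps$ from Lemma \ref{l43} with $\delta/4$. Assume on the contrary that there are
more than $e^{\delta|J|}$ records along a sequence of triples $(n,N,J)$ with
$|J|\to\infty$.

\emph{Step 1: the dense and sparse parts of $J$.} Let $L$ and $1/\gamma$ be powers of
two. Denote by $D(L,\gamma)$ the union of the dyadic intervals of length at least $L$ in
which $J$ has density greater than $\gamma$. Then $|D(L,\gamma)|\le|J|/\gamma$, and each
interval of length $L$ contains at most $2\gamma L$ points of $J\setminus D(L,\gamma)$.
Passing to a subsequence, we assume that $|J\cap D(L,\gamma)|/|J|$ has a limit
$\mu(L,\gamma)$ for all $L,\gamma$. Put $\mu^*:=\sup_\gamma\inf_L\mu(L,\gamma)$.

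Fix $0<\eta\le\delta/16$ with $(2B)^{4\eta}\le e^{\delta/4}$. We make the following
choices, in this order:
\begin{enumerate}[\upshape(a)]
\item $\gamma_0$ with $\inf_L\mu(L,\gamma_0)>\mu^*-\eta$;
\item $\gamma_1\le\gamma_0$ with $2\gamma_1\le\gamma(B,\eta)$ and with
$\gamma_1/(\delta\gamma_0)$ sufficiently small in terms of $q$, then $L_1$ with
$\mu(L_1,\gamma_1)<\mu^*+\eta$;
\item $r$ for which Lemma \ref{l41} holds with $\sigma=\eta$ and all $\ell\le L_1^*$;
\item $\gamma_2\le\gamma_0$ with $2\gamma_2\le\gamma(rB,1)$, then $L_2\ge rB$ with
$\mu(L_2,\gamma_2)<\mu^*+\eta$;
\item a large $j$, with $T_j>L_1^*,L_2^*$.
\end{enumerate}
Here $L_1^*$ and $L_2^*$ come from Lemma \ref{l42} for $(B,\eta,L_1)$ and $(rB,1,L_2)$.
Set
\[
D:=D(T_j,\gamma_0),\quad
J_1:=J\setminus\bigl(D(L_1,\gamma_1)\cup D(L_2,\gamma_2)\bigr),\quad
J_2:=J\setminus(J_1\cup D).
\]
Both sets $D(L_i,\gamma_i)$ contain $D$, so eventually $|J_2|\le4\eta|J|$. By fixing
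$m_0$ and the carries on $J_2$ suitably, we keep at least $ce^{3\delta|J|/4}$ records.

Call the components of $[0,N)\setminus D$ the gaps. There are at most
$1+|J|/(\gamma_0T_j)$ of them. A record is determined by the carries on the gaps
together with the positions and values of the non-zero carries read in $D$. These
positions have density at most $d_j/T_j$ in $D$. Hence, by Lemma \ref{l43}, if $j$ is
large then at most $Ce^{3\delta|J|/8}$ records correspond to each value of the vector
$(V_I(s))_{I\text{ gap}}$. So we may choose a random carry sequence $s$ for which this
vector has entropy at least $\delta|J|/4$.

Let $s'$ agree with $s$ on $J_1$ and vanish elsewhere, and let $U:=V_{[0,N)}(s')$. We
estimate $H(U^{(r)})$ in two ways, with constants $c,C$ depending only on $q$.

\emph{Step 2: a lower bound.} Use the partition of Lemma \ref{l42} for
$(J_1,B,\eta,L_1)$, with length $m$. Each of its intervals meets at most one gap, so the
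values $V_I(s')$ determine the above vector. Let $g_I$ be the entropy of $V_I(s')$ given
the preceding values. Then
\[
\sum_Ig_I\ge\delta|J|/4,\qquad g_I\le C|J_1\cap I|\le C\gamma_1m,\qquad
h_I(U)\ge g_I-\log\Pi_I.
\]
The intervals with $h_I(U)<\eta$ contribute at most $2\eta|J|\le\delta|J|/8$ to
$\sum g_I$. There are thus at least $c\delta|J|/(\gamma_1m)$ other intervals, and Lemma
\ref{l41} yields
\[
H(U^{(r)})\ge c\delta|J|/\gamma_1.
\]

\emph{Step 3: an upper bound.} Let $\tilde s$ be the sum of $r$ independent copies of
$s$, and $\tilde s'$ its part on $J_1$. Use the partition of Lemma \ref{l42} for
$(J_1,rB,1,L_2)$, with length $m'$, and reveal the pairs $(V_I(\tilde s),V_I(\tilde s'))$
from left to right. They determine $U^{(r)}$.

If $I=[u,v)$ lies in a gap, then the two entries differ by a known number. Moreover
$V_{[0,v)}(\tilde s)\equiv-arm_0$ modulo $b^v$ by \eqref{31}, so at most $\Pi_I$ pairs
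are possible. At most $3|D|/m'+2$ other intervals meet $[0,N)$. For each of them there
are at most $(3rBm'a^{m'})^2\le C^{m'}$ pairs, because $m'\ge rB$. Hence
\[
H(U^{(r)})\le|J|+C|J|/\gamma_0+CL_2^*.
\]
In view of (b), this contradicts Step 2 as $|J|\to\infty$.
\end{proof}

Here is the structure theorem announced in the introduction.

\begin{corollary}\label{c45}
For each $\delta>0$ there is $\eps>0$ with the following property. For every
non-decreasing function $\omega\ge1$ with $\omega(L)=o(L)$ there are a rule and $K$ such
that, whenever $0\le n<N$ and $t\ge K\log N$, the $\eps$-admissible roundings of the
elements of $F(N,t)$ have at most $e^{\delta t}$ records, and each of these satisfies
\[
\sum_{I\text{ skipped}}\omega(|I|)\le\delta t.
\]
\end{corollary}

\begin{proof}
Apply Proposition \ref{p34} with $\delta/3$, obtaining a constant $K_1$, and then
Proposition \ref{p44} with $\delta/(3K_1)$. This gives the first assertion for any rule.
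Now choose $T_j$ with $\sqrt{\omega(T_j)/T_j}\le2^{-j}\delta/(8B)$, and let
$d_j:=\lceil\sqrt{\omega(T_j)T_j}\,\rceil$. By \eqref{35} the quota $d_j$ is reached at
most $8Bt/d_j$ times. So the sum is at most $8Bt\sum_j\omega(T_j)/d_j\le\delta t$.
\end{proof}

By \eqref{32}, the carries on a read interval $I=[u,v)$ determine the class $m^*$ of
$m_v$ modulo $a^{|I|}$. Since $q^{|I|}\le a^{|I|}$, the indicator function of the set
\begin{equation}\label{42}
\{\xi:\operatorname{dist}(\xi q^v-m^*,a^{|I|}\ZZ)\le1\}
\end{equation}
is $C$-thin on $I$.

\section{Preparation of the proof of Theorem \ref{t12}}\label{s5}

Henceforth $q<2^{89/128}$. We fix an integer $Q\ge3$ and $\tau>0$ such that
\begin{equation}\label{51}
\Bigl(1-\frac2Q\Bigr)\Bigl(\frac{89}{128}-2\tau\Bigr)>\log_2q.
\end{equation}
The multiples of $Q$ are called \emph{reserved} indices. We write
$\nu_n=\nu_n^\flat*\nu_n^\sharp$, where $\nu_n^\sharp:=\nu_{[0,n)\cap Q\ZZ}$ and
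$\nu_n^\flat:=\nu_{[0,n)\setminus Q\ZZ}$. We also fix a Schwartz function $\Phi\ge0$ such
that $\Phi\ge1$ on $[-1,1]$ and $\hat\Phi$ vanishes outside $[-\frac12,\frac12]$.

The next proposition is the step that passes beyond $\sqrt2$. It gives an $L^2$ bound in
\emph{every} window of length $2q^n$, although the measure is spread over a length of
order $q^N$ and most of its last $n$ digits are missing.

\begin{proposition}\label{p51}
There are an integer $\Lambda\ge2$, a constant $K$ and a non-decreasing function
$\omega(L)=o(L)$ with the following property. Let $n$ be large and $N=\Lambda n$. Given
any record, let $\mu$ be the convolution of $\nu_n^\sharp$, of the measures $\nu_I$ for
the skipped intervals, and of the measures $\lambda_I$ for the read intervals. Then for
each real interval $W$ of length $2q^n$
\begin{equation}\label{52}
\sum_{y\in\ZZ\cap W}\mu([y,y+1))^2\le N^Kq^{n-2N}\exp\sum_{I\text{ skipped}}\omega(|I|).
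\end{equation}
\end{proposition}

\begin{proof}
We write $\lessapprox$ for inequalities valid up to a factor
$C\exp\sum_{I\text{ skipped}}\omega(|I|)$, where $\omega(L)=o(L)$ depends only on $q$. A
constant factor for each skipped or read interval is thus harmless.

A \emph{block} is an interval of indices that starts at a reserved index and whose length
$T$ is a multiple of $16Q$. It has $T':=(1-1/Q)T$ unreserved indices. The binary entropy
of $3/16$ is $0.6962\ldots>89/128=0.6953\ldots$, so \eqref{51} gives for large $T$
\begin{equation}\label{53}
\binom{T'}{3T'/16}\ge q^T\quad\text{and}\quad2^{(89/128-2\tau)T'}\ge q^T.
\end{equation}
Choose such lengths $T(L)\to\infty$ so slowly that $T(L)=o(L)$ and that Lemma \ref{l24}
loses only a factor $e^{o(L)}$ for at most $L/T(L)$ words of length $T(L)$. In each
skipped interval of length $L$ we place as many consecutive blocks of length $T(L)$ as
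possible. They cover all but $o(L)$ of its indices.

\emph{Step 1: two correlated words.} On the unreserved indices of each block choose
independently a uniform word $z$, the \emph{centre}, and two uniform words $\eta,\eta'$
having exactly $3T'/16$ ones. Use $z+\eta$ and $z+\eta'$, modulo $2$, as digits of two
random numbers $X$ and $X'$. Choose all the other digits, and the summands with laws
$\lambda_I$, independently for $X$ and $X'$.

Both numbers have law $\mu$. Given the centres, they are independent and identically
distributed. By Jensen's inequality the left side of \eqref{52} is therefore at most
$\EE\Delta$, where $\Delta$ is the indicator function of the event
$\lfloor X\rfloor=\lfloor X'\rfloor\in W$.

\emph{Step 2: the words agree often.} For a block $\beta$ put
\[
Z_\beta:=\sum_k\bigl(\eta_k-\tfrac3{16}\bigr)\bigl(\eta'_k-\tfrac3{16}\bigr),\qquad
M_\beta:=\exp\bigl(Z_\beta/\sqrt{T'}\bigr).
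\]
The two words agree at exactly $\frac{89}{128}T'+2Z_\beta$ unreserved indices of $\beta$.
We call $\beta$ \emph{bad} if $Z_\beta<-\tau T'$.

Given the centres, $\Delta$ and $Z_\beta$ are positive semidefinite kernels in the two
independent samples. By Schur's product theorem so are the $M_\beta-1$ and all products
of these kernels, and such kernels have non-negative expectation. Hence deleting factors
$M_\beta$ can only decrease
\[
\mathcal Z:=\EE\Bigl(\Delta\prod_\beta M_\beta\Bigr).
\]
In particular $\EE\Delta\le\mathcal Z$, and the event that a given block is bad
contributes at most $e^{-\tau\sqrt{T'}}\mathcal Z$ to $\mathcal Z$.

Let $\mathcal G$ be the event that the total length of the bad blocks is at most
$2\sum_\beta Te^{-\tau\sqrt{T'}}$. By Markov's inequality it contributes at least
$\mathcal Z/2$. Since $\prod M_\beta\le\exp\sum_\beta\sqrt{T'}\lessapprox1$, we obtain
\begin{equation}\label{54}
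\EE\Delta\lessapprox\PP\bigl(\mathcal G,\ \lfloor X\rfloor\in W,\ |X-X'|\le1\bigr).
\end{equation}

For a read interval $I=[u,v)$ put $A:=a^{|I|}$, and let $q^vl/A$ and $q^vl'/A$ be its
summands in $X$ and $X'$. Each value $(l,j)$ of $(l,l-l')$ has probability at most
$A^{-2}\Phi(j/A)$. At the cost of a constant factor for each read interval, we may thus
assume in \eqref{54} that $l$ is uniform on $[0,A)$, and that $l-l'$ is independent of
$l$ and has law proportional to $\Phi(j/A)$.

\emph{Step 3: the location.} Condition on all the differences of corresponding digits and
summands, and on the digits of $X$ other than the unreserved digits of the blocks. This
determines $X-X'$ and the bad blocks. The summands of $X$ for the read intervals keep
their laws $\lambda_I$. In each block, the unreserved digits at which the two words agree
remain independent and uniform.

By \eqref{53}, the word of $X$ in a block that is not bad is therefore uniform on a rich
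set. In a bad block its law is at most $2^T$ times the uniform law on the rich set
$\{0,1\}^T$. On $\mathcal G$ the product of these factors is $\lessapprox1$. By Lemmas
\ref{l24} and \ref{l25} (i), the conditional probability that $\lfloor X\rfloor\in W$ is
then $\lessapprox q^{n-N}$. Thus
\begin{equation}\label{55}
\EE\Delta\lessapprox q^{n-N}\,\EE\,\Phi(X-X')\lessapprox
q^{n-N}\int_{-1}^1\bigl|\EE e^{2\pi i\xi(X-X')}\bigr|\,d\xi.
\end{equation}

\emph{Step 4: the difference.} The integrand is a product of factors not exceeding $1$.
The unreserved digits of the blocks of a skipped interval $I$ contribute an average, over
the centres, of functions $|\hat\pi|^2$. Each $\pi$ is $e^{o(|I|)}$-flat on $I$ by
\eqref{53} and Lemma \ref{l24}. So this factor is $e^{o(|I|)}$-thin on $I$ by Lemma
\ref{l25} (iii).

By Poisson summation, the factor of a read interval $I=[u,v)$ vanishes unless
$\operatorname{dist}(\xi q^v,a^{|I|}\ZZ)\le1/2$. It is thus $C$-thin. On its support
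$\|\xi q^k\|\le\rho^{v-k}$ for $k\in I$, so that $\ee(\xi,I)\le C$.

Finally, we apply Lemma \ref{l32} to the reserved digits of $[0,n)$ and of the skipped
intervals. It follows that the integrand is $\lessapprox e^{-c\,\ee_N(\xi)}$ times the
product of the thin factors, where $c$ depends only on $q$ and $Q$. Take $\Lambda$ from
Corollary \ref{c35} for this $c$. By that corollary and Lemma \ref{l25} (ii), the
integral in \eqref{55} is $\lessapprox N^Kq^{-N}$.
\end{proof}

\begin{lemma}\label{l52}
There are $c_1>0$ and $K$ such that for all $n\ge2$
\[
\int_{-R}^R\Bigl(|\hat\nu_n^\flat(\xi)|^2+q^{-2n}\bigl|(\hat\nu_n^\flat)'(\xi)\bigr|^2\Bigr)
e^{c_1\ee_n(\xi)}\,d\xi\le n^Kq^{-n}.
\]
\end{lemma}

\begin{proof}
By the product rule it suffices to estimate the first term, uniformly when at most one
digit is deleted from $\nu_n^\flat$. Such a deletion affects only the constants below.

The indices $k\equiv1\pmod Q$ give a factor at most $Ce^{-c\,\ee_n(\xi)}$ by Lemma
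\ref{l32}. Let $g(\xi)$ be the product of the factors $\cos^2(\pi\xi q^k)$ with
$k\not\equiv0,1\pmod Q$. As $2^{Q-2}\ge q^Q$, Lemmas \ref{l24} and \ref{l25} (iii) show
that the part of $g$ belonging to any interval $I$ is $e^{o(|I|)}$-thin on $I$.

Apply Corollary \ref{c45} to records on $[0,n)$, with $\delta=c/8$ and a suitable
$\omega$. For each record, use this thinness on the skipped intervals and \eqref{42} on
the read ones. By Lemma \ref{l25} (ii),
\[
\int_{F(n,t)}g\le Ce^{ct/4}q^{-n}\quad\text{for }t\ge K\log n.
\]
Summing over $t$, we obtain the lemma with $c_1=c/2$.
\end{proof}

\section{Proof of Theorem \ref{t12}}\label{s6}

We use the monotone and translation invariant norms
\[
\|h\|_{(N)}:=\int_\RR\ \sup_{|y-x|\le q^N}|h(y)|\,dx,
\]
and the numbers $M_N:=\max_{m\le N}\sup_xq^m\nu_m([x,x+1])$. Cutting $\RR$ into intervals
of length $q^n$, we see that
\begin{equation}\label{61}
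q^N\|h*\nu_{[n,N)}\|_\infty\le CM_N\|h\|_{(n)}\quad\text{for }n\le N.
\end{equation}

\begin{lemma}\label{l61}
For each $\delta>0$ there is $K$ with the following property. Let $n$ be large,
$N=\Lambda n$ and $t\ge K\log N$. Then there is a smooth function $\Omega:\RR\to[0,1]$,
equal to $1$ on $F(N,t)$, with $|\Omega'|\le Kq^N$, and such that
\[
\|h\|_{(N)}\le e^{3\delta t}q^{n/2}\bigl(\|\hat g\|_2+q^{-n}\|\hat g'\|_2\bigr)
\]
whenever $\hat g$ is smooth and supported in $[-R,R]$, and
$\hat h=\Omega\,\hat g\,\hat\nu_n^\sharp\,\hat\nu_{[n,N)}$.
\end{lemma}

\begin{proof}
Take $\eps$ from Corollary \ref{c45}. Let $\chi\ge0$ be smooth, supported in
$[\theta-1-\eps,\theta+\eps]$, and such that $\sum_{m\in\ZZ}\chi(x-m)=1$. Round $\xi$ at
random, choosing the $m_k$ independently with probabilities $\chi(\xi q^k-m_k)$. Use the
rule of Corollary \ref{c45} for the function $\omega+\log C_\chi$, where $\omega$ comes
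from Proposition \ref{p51} and $C_\chi$ is a large constant depending only on $\chi$ and
$q$.

Let $\Omega_\rec(\xi)$ be the probability of obtaining the record $\rec$. Let $\Omega$ be
the sum of the $\Omega_\rec$ over the at most $e^{\delta t}$ records of the corollary.
Then $0\le\Omega\le1$, $\Omega=1$ on $F(N,t)$, and $|\Omega'|\le Kq^N$.

Each $\Omega_\rec$ is a product over the read intervals $I=[u,v)$. Put $A:=a^{|I|}$. By
\eqref{31} and \eqref{32} the factor belonging to $I$ is
\[
\sum_{m\equiv m^*\ (\mathrm{mod}\ A)}\Psi(\xi q^v-m),\qquad
\Psi(x):=\prod_{k=u}^v\chi\bigl(\rho^{v-k}x+a^{-1}q^kV_{[k,v)}(s)\bigr).
\]
The function $\Psi$ is supported in $[-1,1]$. Since $\sum\rho^i$ converges, its first two
derivatives are bounded independently of $I$ and $s$. By Poisson summation, the factor is
the Fourier transform of a complex measure on the points $q^vl/A$, $l\in\ZZ$, with masses
$O\bigl(A^{-1}(1+|l/A|)^{-2}\bigr)$. The modulus of this measure is at most $C_\chi$
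times an average of translates of $\lambda_I$. Therefore
\begin{equation}\label{62}
\|h\|_{(N)}\le\sum_\rec C_\chi^{\,1+k(\rec)}\bigl\||g|*\mu_\rec\bigr\|_{(N)},
\end{equation}
where $k(\rec)$ is the number of skipped intervals and $\mu_\rec$ is the measure of
Proposition \ref{p51}.

Let $g_j$ be the restriction of $g$ to $[jq^n,(j+1)q^n)$. Let $\gamma_j^2$ be the
integral of $|g|^2+|g'|^2$ over the $1$-neighborhood of this interval. As $\hat g$ is
supported in $[-R,R]$, the Cauchy--Schwarz inequality and Plancherel's theorem give
\[
\sum_j\gamma_j\le C\bigl(\|\hat g\|_2+q^{-n}\|\hat g'\|_2\bigr).
\]
The squares of the suprema of $|g_j|$ over disjoint unit intervals add up to at most
$C\gamma_j^2$. Also, $|g_j|*\mu_\rec$ is supported in an interval of length $Cq^N$. Hence
the Cauchy--Schwarz inequality and \eqref{52} yield
\[
\bigl\||g_j|*\mu_\rec\bigr\|_{(N)}\le Cq^N\bigl\||g_j|*\mu_\rec\bigr\|_\infty
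\le N^Cq^{n/2}\gamma_j\exp\sum_{I\text{ skipped}}\omega(|I|).
\]
We insert this in \eqref{62}, and take $K$ so large that the remaining constants and
$N^C$ are absorbed by $e^{\delta t}$.
\end{proof}

\begin{proposition}\label{p62}
If $\hat\psi$ is smooth and compactly supported in $\RR\setminus\{0\}$, then
\[
q^N\|\psi*\nu_N\|_\infty\le C_\psi N^{-2}M_N\quad\text{for all }N\ge1.
\]
\end{proposition}

\begin{proof}
Choose $R$ with $\operatorname{supp}\hat\psi\subset[-R,R]$, and let $N$ be large. Put
\[
n_0:=\lfloor N^{1/3}\rfloor,\quad t_0:=\min_{\operatorname{supp}\hat\psi}\ee_{n_0},\quad
n_i:=\Lambda^in_0,\quad t_i:=\Lambda^{2i}t_0.
\]
By \eqref{33}, $t_0/\log N\to\infty$. Let $p$ be the first index with $t_p>n_p+1$; then
$n_p\le Cn_0^2\le N$.

For $0\le i<p$ let $\Omega_i$ be given by Lemma \ref{l61} with $n=n_i$, $t=t_{i+1}$ and
$\delta=c_1/(12\Lambda^2)$. For $0\le i\le p$ define
$\hat\psi_i:=\hat\psi\prod_{j<i}(1-\Omega_j)$. We have $|\hat\psi_i|\le C$ and
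$|\hat\psi_i'|\le Cq^{n_i}$, and $\ee_{n_i}\ge t_i$ on the support of $\hat\psi_i$. In
particular $\hat\psi_p=0$, so that $\hat\psi=\sum_{i<p}\Omega_i\hat\psi_i$.

By Lemma \ref{l52} the function $g_i:=\psi_i*\nu_{n_i}^\flat$ satisfies
\[
q^{n_i/2}\bigl(\|\hat g_i\|_2+q^{-n_i}\|\hat g_i'\|_2\bigr)\le N^Ce^{-c_1t_i/2}.
\]
Since $3\delta t_{i+1}=c_1t_i/4$, the corresponding function $h_i$ of Lemma \ref{l61}
satisfies
\[
\|h_i\|_{(n_{i+1})}\le N^Ce^{-c_1t_i/4}\le N^{-3}.
\]
Finally, $\psi*\nu_N=\sum_{i<p}h_i*\nu_{[n_{i+1},N)}$, and we apply \eqref{61}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t12}]
Let $\hat\phi$ be smooth, compactly supported and equal to $1$ on $[-1,1]$. Put
$\phi_j(x):=q^{-j}\phi(q^{-j}x)$ and $f_N:=\nu*\phi_{-N}$. Multiplication by $q^N$ maps
$\nu$ to $\nu_N*\nu$, so that
\begin{equation}\label{63}
f_{N-j}(q^{-N}x)=q^N(\phi_j*\nu_N*\nu)(x).
\end{equation}
Proposition \ref{p62} with $\psi=\phi_0-\phi_1$ gives
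$\|f_N-f_{N-1}\|_\infty\le CN^{-2}M_N$.

On the other hand, $\Phi*\phi=\Phi$, and $\Phi*\nu\ge c$ on some unit interval. So
\eqref{63} implies that $M_N\le C\max_{m\le N}\|f_m\|_\infty$. For each $N_0$ we thus
have $M_N\le C(N_0)+CM_N/N_0$. Taking $N_0$ large, we see that $(M_N)$ is bounded. Hence
$f_N$ converges uniformly, and its limit $f$ is a continuous density of $\nu$.

Since $(M_N)$ is bounded, the derivative of $q^N\phi_j*\nu_N$ is $O(q^{-j})$ for $j\ge0$,
uniformly in $N$. By \eqref{63}, this function differs from $f_{N-j}(q^{-N}x)$ by
$O(q^{-j})$. Fix $k\in\ZZ$, apply Proposition \ref{p62} to $\phi_k-\phi_j$, and let first
$N$ and then $j$ tend to infinity. We find that
\[
q^N(\phi_k*\nu_N)(x)-f(q^{-N}x)\to0\quad\text{uniformly in }x.
\]

If $\psi$ is continuous and integrable and $\hat\psi$ has compact support, then
$\psi=\psi*\phi_k$ for some $k$. As $f$ is bounded and uniformly continuous, it follows
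that
\[
q^N(\psi*\nu_N)(x)-f(q^{-N}x)\int\psi\to0\quad\text{uniformly in }x.
\]
The indicator function of $[-h,0]$ lies between two such functions whose integrals are
arbitrarily close to $h$; see \cite{V}. This completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{t13} and \ref{t11}}\label{s7}

\begin{proof}[Proof of Theorem \ref{t13}]
Let $S_0(x):=qx$ and $S_1(x):=qx-1$. Since $f=\frac q2(f\circ S_0+f\circ S_1)$, both maps
send the zero set $Z_0\subset\RR$ of $f$ into itself. Assume on the contrary that $Z_0$
meets $(0,\frac1{q-1})$.

Put $x_0:=1/(q^2-1)$. As $q<\varphi$, both maps send $[x_0,qx_0]$ into
$(0,\frac1{q-1})$. Choose $\eta>0$ so small that $I:=[\eta,\frac1{q-1}-\eta]$ contains
$[x_0,qx_0]$ and its two images, and that $Z:=Z_0\cap I$ is non-empty.

Iterating $S_0$ or $S_1$ brings each point of $I$ into $[x_0,qx_0]$ in boundedly many
steps, without leaving $I$. Hence for all large $k$ every $x\in I$ is mapped into $I$ by
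at least $2^{ck}$ compositions of length $k$. The images are $b^{-k}$-separated.

The set $Z$ is porous. Indeed, let $E$ be a short interval whose middle third contains a
point $x\in Z$. Some composition of length $n$, with $q^n|E|$ bounded, maps $x$ into $I$
and $E$ onto an interval containing $[0,\frac1{q-1}]$. The preimage of a fixed interval on
which $f>0$ is then a subinterval of $E$, of length at least $c|E|$, that is disjoint from
$Z$.

Let $Z':=Z_0\cap[\frac\eta2,\frac1{q-1}-\frac\eta2]$. Finitely many affine copies of $Z$
cover $Z'$, so $\mathcal N(Z',\eps)\le C\mathcal N(Z,\eps)$. Now let $\eps:=b^{-k}$ with
$k$ large. For $x\in Z$ and $n\ge k$ put
\[
A:=q^n(Z-x)\cap[-\eta/2,\eta/2],
\]
and let $A'$ be the set of images of $x$ in $I$ under the compositions of length $n$.
Then $A+A'\subset Z'$. Varying only the last $k$ maps, we find $2^{ck}$ points of $A'$
that are $\eps$-separated. By Proposition \ref{p23},
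\[
\mathcal N(A,\eps)\le C\eps^\delta\mathcal N(Z,\eps),
\]
where $C$ and $\delta>0$ are independent of $k$, $n$ and $x$.

Consequently, for each sufficiently short interval $E$, the set $Z\cap E$ is covered by
$C\eps^\delta\mathcal N(Z,\eps)$ intervals of length $\eps|E|$. Iterating this, we see
that the upper box dimension $d$ of $Z$ satisfies
\[
d\le\frac{\log\bigl(C\mathcal N(Z,\eps)\bigr)}{\log(1/\eps)}-\delta.
\]
Letting $k\to\infty$ we reach the contradiction $d\le d-\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t11}]
We have already recalled that $L(q)>0$ for $q\ge\varphi$. Let $q<\varphi$; then
$q<2^{89/128}$. By Theorem \ref{t13}, $f\ge c>0$ on $[x_0,qx_0]$. For each large $x$
choose $N$ with $q^{-N}x\in[x_0,qx_0]$. For any fixed $h>0$, Theorem \ref{t12} shows that
$\nu_N([x,x+h])>0$ if $x$ is large enough. Thus $[x,x+h]$ meets the spectrum, and
$L(q)\le h$.
\end{proof}

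\begin{proof}[Proof of Corollary \ref{c14}]
A word of length $N$ begins an expansion of $x$ if and only if its remainder lies in
$[0,\frac1{q-1}]$. By Theorem \ref{t12}, the number of words whose remainder lies in a
closed subinterval $E$ is
\[
2^N\nu_N(q^Nx-E)=\bigl(|E|f(x)+o(1)\bigr)(2/q)^N.
\]
Since $f(x)>0$, this proves (i) and (ii). For (iii), let $E$ be the interval of the
numbers that have an expansion starting with $w$.
\end{proof}

\section{An example and some comments}\label{s8}

\begin{example}
Let $q=8/5$. For every $\eps>0$, each sufficiently large real number lies within $\eps$
of a sum of distinct powers of $8/5$. Each $x\in(0,\frac53)$ has
$\bigl(\frac53f(x)+o(1)\bigr)(5/4)^N$ prefixes of length $N$. The gaps tend to zero also
for $q=21/13$ and $q=55/34$, but not for $q=13/8$ or $q=34/21$.
\end{example}

\begin{remark}\mbox{}
\begin{enumerate}[\upshape(i)]
\item The bound $2^{89/128}$ comes from \eqref{53}. With a proportion $p$ in place of
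$3/16$, both the binary entropy of $p$ and the frequency $1-2p(1-p)$ of agreements have
to exceed $\log_2q$. These two requirements are compatible up to a point just beyond the
Golden Ratio, with almost nothing to spare. We do not know whether Theorem \ref{t12}
holds for all rational $q<2$.
\item The proof is ineffective, because of Proposition \ref{p21} and the compactness
arguments. It gives no rate at which the gaps tend to zero.
\end{enumerate}
\end{remark}

\begin{thebibliography}{99}
\bibitem{AK} S. Akiyama and V. Komornik, \emph{Discrete spectra and Pisot numbers},
J. Number Theory 133 (2013), 375--390.
\bibitem{CZ} P. Corvaja and U. Zannier, \emph{On the rational approximations to the
powers of an algebraic number: solution of two problems of Mahler and Mend\`es France},
Acta Math. 193 (2004), 175--191.
\bibitem{E} P. Erd\H os, \emph{On the smoothness properties of a family of Bernoulli
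convolutions}, Amer. J. Math. 62 (1940), 180--186.
\bibitem{EJK90} P. Erd\H os, I. Jo\'o and V. Komornik, \emph{Characterization of the
unique expansions $1=\sum q^{-n_i}$ and related problems}, Bull. Soc. Math. France 118
(1990), 377--390.
\bibitem{EK} P. Erd\H os and V. Komornik, \emph{Developments in non-integer bases}, Acta
Math. Hungar. 79 (1998), 57--83.
\bibitem{Ev} J.-H. Evertse, \emph{On sums of $S$-units and linear recurrences},
Compositio Math. 53 (1984), 225--244.
\bibitem{F} D.-J. Feng, \emph{On the topology of polynomials with bounded integer
coefficients}, J. Eur. Math. Soc. 18 (2016), 181--193.
\bibitem{G} J. Ginibre, \emph{General formulation of Griffiths' inequalities}, Comm.
Math. Phys. 16 (1970), 310--328.
\bibitem{H} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for
entropy}, Ann. of Math. 180 (2014), 773--822.
\bibitem{KV} V. A. Kaimanovich and A. M. Vershik, \emph{Random walks on discrete groups:
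boundary and entropy}, Ann. Probab. 11 (1983), 457--490.
\bibitem{KK} S. Kittle and C. Kogler, \emph{On $L^p$ density of self-similar measures and
Bernoulli convolutions}, arXiv:2611.17277.
\bibitem{K} W. Krieger, \emph{On unique ergodicity}, Proc. Sixth Berkeley Symposium,
Vol. II (1972), 327--346.
\bibitem{R} A. R\'enyi, \emph{Representations for real numbers and their ergodic
properties}, Acta Math. Acad. Sci. Hungar. 8 (1957), 477--493.
\bibitem{Sc} S. J. Schreiber, \emph{On growth rates of subadditive functions for
semiflows}, J. Differential Equations 148 (1998), 334--350.
\bibitem{S14} P. Shmerkin, \emph{On the exceptional set for absolute continuity of
Bernoulli convolutions}, Geom. Funct. Anal. 24 (2014), 946--958.
\bibitem{S19} P. Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar
measures, and the $L^q$ norms of convolutions}, Ann. of Math. 189 (2019), 319--391.
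\bibitem{V} J. D. Vaaler, \emph{Some extremal functions in Fourier analysis}, Bull. Amer.
Math. Soc. 12 (1985), 183--216.
\bibitem{ZLK} Y. Zou, J. Lu and V. Komornik, \emph{Univoque graphs and multiple
expansions}, arXiv:1911.03383.
\bibitem{P1} \emph{Absolute continuity and sharp $L^r$ thresholds for rational Bernoulli
convolutions}, preprint, arXiv:2612.33422.
\bibitem{P2} \emph{Absolute continuity and sharp integrability thresholds for algebraic
Bernoulli convolutions outside the Salem case}, preprint, arXiv:2612.39357.
\end{thebibliography}
\end{document}
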